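\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,array}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\SD}{\mathsf{SD}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\SubExt}{\mathsf{SubExt}}
\newcommand{\CB}{\mathsf{CB}}
\newcommand{\Samp}{\mathsf{Samp}}
\newcommand{\Com}{\mathsf{Com}}
\newcommand{\Seed}{\mathsf{Seed}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\Sel}{\mathsf{Sel}}
\newcommand{\Score}{\mathsf{Score}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}

\title{A Short Construction of Two-Source Sub-Extractors\\ and Ramsey Graphs}
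\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2015, Cohen constructed $2^{(\log\log n)^{O(1)}}$-Ramsey graphs on $n$
vertices. He obtained them from a two-source sub-extractor for polylogarithmic
entropy $k$ with error $2^{-k^{\Omega(1)}}$, built by running the
challenge-response mechanism on top of Li's block-source extractor. Two-source
extractors give other proofs of the Ramsey bound, but at this entropy the known
ones have only inverse polynomial error.

We give a short proof of Cohen's sub-extractor theorem whose only external
ingredient is a seeded extractor. The proof also gives $\Omega(k)$ output bits
and inner-entropy $k-o(k)$.
\end{abstract}

\tableofcontents

\section{Introduction}

Every graph on $n$ vertices has a clique or an independent set of size
$\Omega(\log n)$, and Erd\H{o}s~\cite{Erd47} showed that a random graph has none
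of size much beyond $2\log n$. He asked for a construction that does as well.
We consider the bipartite form of this problem, to which the original one
reduces.

\begin{definition}[Bipartite Ramsey graphs]
A bipartite graph is \emph{$K$-Ramsey} if between any $K$ left vertices and any
$K$ right vertices there is both an edge and a non-edge.
\end{definition}

A family of graphs is \emph{explicit} if adjacency can be decided in time
polynomial in the length of the vertex names. For a long time the best explicit
bound, known only for non-bipartite graphs, was the
$2^{O(\sqrt{\log n\log\log n})}$ of Frankl and Wilson~\cite{FW81}. Barak, Rao,
Shaltiel and Wigderson~\cite{BRSW12} improved on it using the challenge-response
mechanism of~\cite{BKSSW10}. Cohen~\cite{Coh15}, and independently Chattopadhyay
and Zuckerman~\cite{CZ19}, then proved the following.

\begin{theorem}[Ramsey graphs]\label{thm:ramsey}
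There are explicit bipartite $2^{(\log\log n)^{O(1)}}$-Ramsey graphs with $n$
vertices on each side.
\end{theorem}

The bound has since been lowered to $\polylog(n)$ by Li~\cite{Li23}. Our
concern is the simplicity of the proof. Cohen derived Theorem~\ref{thm:ramsey}
from a stronger theorem, which we reprove in full.

\subsection{Two-source dispersers and sub-extractors}

An \emph{$(n,k)$-source} is a random variable on $\bits^n$ with min-entropy at
least $k$, meaning that no value has probability above $2^{-k}$. Conditioning a
source $X$ on an event $X\in A$ of probability at least $2^{-\Delta}$ gives a
\emph{deficiency $\Delta$ subsource} $X'\subset X$. Two distributions are
\emph{$\eps$-close} if their statistical distance $\SD$ is at most $\eps$.

\begin{definition}[Dispersers and sub-extractors]
Let $f\colon\bits^n\times\bits^n\to\bits^m$. We call $f$
\begin{itemize}
\item a \emph{zero-error disperser} for entropy $k$ if $f(X,Y)$ takes all $2^m$
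values whenever $X,Y$ are independent $(n,k)$-sources;
\item a \emph{sub-extractor} for outer-entropy $k$ and inner-entropy $k'$, with
error $\eps$, if all independent $(n,k)$-sources $X,Y$ have subsources $X',Y'$
of min-entropy at least $k'$ for which $f(X',Y')$ is $\eps$-close to uniform.
\end{itemize}
If one can always take $X'=X$ and $Y'=Y$, then $f$ is a \emph{two-source
extractor}.
\end{definition}

The main theorem of~\cite{Coh15} is an explicit sub-extractor for outer-entropy
$k=\polylog(n)$, with inner-entropy and output length $k^{\Omega(1)}$ and error
$2^{-k^{\Omega(1)}}$. We prove it in the following form.

\begin{theorem}[Two-source sub-extractors]\label{thm:main}
There is a universal constant $C$ such that for all sufficiently large $n$ and
all $\log^C n\le k\le n$, there is a $\poly(n)$-time computable function
\[
\SubExt\colon\bits^n\times\bits^n\to\bits^m,\qquad m=\Omega(k),
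\]
that is a sub-extractor for outer-entropy $k$ and inner-entropy $k-k^{4/5}$,
with error $2^{-k^{1/4}}$. It is also a zero-error disperser for entropy $k$.
\end{theorem}

For $k=\lceil\log^C n\rceil$, the first output bit defines a $2^k$-Ramsey graph
with $2^n$ vertices on each side. Passing to induced subgraphs for the other
sizes gives Theorem~\ref{thm:ramsey}. Inner-entropy $k-o(k)$ was posed as an
open problem in~\cite{Coh15}, and Theorem~\ref{thm:main} achieves it while
keeping the error $2^{-k^{\Omega(1)}}$.

\subsection{Earlier proofs and borrowed ideas}

Table~\ref{tab:proofs} compares what the various proofs rely on. The extractors
of~\cite{CZ19,Li16} have error $n^{-\Omega(1)}$. For $k=\log^C n$ this is
$2^{-\Omega(k^{1/C})}$, but it does not improve as $k$ grows. The most direct
route to Theorem~\ref{thm:ramsey} that we know of is that of Ben-Aroya, Doron
and Ta-Shma~\cite{BDT17}, which gives one bit with constant error. Smaller error
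is known for two-source condensers~\cite{BCDT19}, and recently for extractors
with constant entropy rate~\cite{Li26} or entropy
$n^{1-\Omega(1)}$~\cite{DG26}. Our proof does not give a two-source extractor.

\begin{table}[ht]\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|m{2.4cm}|m{8.2cm}|m{4cm}|}\hline
Construction & Ingredients beyond seeded extractors & Object and error\\ \hline\hline
\cite{Coh15} & Block-source extractor of~\cite{Li15}, somewhere extractor
of~\cite{BRSW12}, challenge-response on entropy-trees
& sub-extractor, $2^{-k^{\Omega(1)}}$\\ \hline
\cite{CZ19,Li16} & Non-malleable extractors, a derandomized Ajtai--Linial
function, bounded independence fools $\mathsf{AC}^0$
& extractor, $n^{-\Omega(1)}$\\ \hline
\cite{BDT17} & Non-malleable extractors, seeded dispersers, bounded independence
fools majority & extractor, constant\\ \hline\hline
This paper & Lemma~\ref{lem:cb} and a moment computation, both proved here
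& sub-extractor, $2^{-k^{1/4}}$\\ \hline
\end{tabular}
\caption{Constructions for polylogarithmic entropy.}\label{tab:proofs}
\end{table}

The closest earlier work is~\cite{BDT17}, whose outline our first step follows.
Turning two sources into many bits, most of them almost $t$-wise independent,
is due to~\cite{Li15,CZ19}. Grouping seeds so that at most $\sqrt N$ of $N$ bits
are bad is from~\cite{BDT17}, and summing such bits goes back
to~\cite{Vio14,CS16}. Lemma~\ref{lem:cb} is a correlation breaker with
advice~\cite{Coh15b,CGL16} based on alternating extraction~\cite{DP07}, and its
induction is a form of the independence-preserving arguments
of~\cite{CS16,CGL21}. Cutting a source where its prefix has collected enough
entropy is from~\cite{Ta96}. Giving up a part of the source that has entropy, in
order to make a decision almost constant, is an idea of~\cite{Coh15}. Using a
short output as an index to a long one is due to Gabizon and
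Shaltiel~\cite{GS08}.

Two things are, to our knowledge, new. The main one is the selection rule of
Step~2 together with its analysis. It takes the place of both the
challenge-response mechanism and the resilient function. The other is that our
correlation breaker has no flip-flop or look-ahead: each round is one
extraction, with either a short or a long seed.

\subsection{Organization of this paper}

Section~\ref{sec:overview} is an informal overview, on which the proofs do not
depend. Section~\ref{sec:prelim} states the one result we quote, and
Section~\ref{sec:cb} builds the correlation breaker. The sub-extractor is
defined in Section~\ref{sec:construction} and analyzed in
Section~\ref{sec:analysis}. Section~\ref{sec:open} contains open problems.

\section{Overview of the Construction and Analysis}\label{sec:overview}

\paragraph{It suffices to select an index.}
Applying a seeded extractor to $y$ with each of its $M=\poly(n)$ seeds gives $M$
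strings. One of them, say the $i$th, is a usable seed for extracting from $x$.
We do not know $i$, but we are free to pass to subsources. So we look for a
function $\Sel(x,y)\in[M]$ that can be \emph{steered}: for every $i$, there
should be large subsources on which it almost always equals $i$.

\paragraph{The last alarm wins.}
For each prefix length $p$ and each index $i$ we set up an \emph{alarm} $(p,i)$,
which reads $y$ and only the first $p$ bits of $x$. The alarms are ordered
lexicographically, and $\Sel$ returns the index of the last one that rings.

To steer $\Sel$ to $i$, take the length $p$ at which the prefix of $X$ has just
collected a modest amount of entropy. We have no control over the alarms before
$(p,i)$, but they are irrelevant once $(p,i)$ rings. The alarms from $(p,i)$
onward all see enough entropy, and behave like rare, independent events. So when
$(p,i)$ rings, it is almost always the last to do so. Moreover, this alarm reads
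a prefix that takes few values. Hence the event that it rings is a union of few
rectangles, and one of them gives the subsources.

\paragraph{Building the alarms.}
An alarm adds up $N=\poly(n)$ signs and rings if the sum is at least
$3\sqrt{rN}$ in absolute value, where $2^{-r}$ is the target error. Apart from
$\sqrt N$ bad signs per alarm, the signs have bounded independence up to a tiny
error, so we know the low moments of the sums. Instead of conditioning on
$(p,i)$ ringing, we weight each input by a high even power of its sum. The
probability of failure is then bounded by comparing moments.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$, and we identify $[2^b]$ with $\bits^b$. For
$x\in\bits^n$, let $x_{\le p}$ be $x$ with its last $n-p$ bits set to zero.
Passing to a deficiency $\Delta$ subsource multiplies probabilities by at most
$2^\Delta$, and deficiencies add when this is repeated. For a random string $R$
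and a random variable $Z$, put
\[
\delta(R\mid Z)=\SD\big((R,Z),(U,Z)\big),
\]
where $U$ is an independent uniform string of the same length as $R$. This is
the average over $z\sim Z$ of the distance from uniform of $R$ given $Z=z$.

A function $\Ext\colon\bits^n\times\bits^\ell\to\bits^m$ is a (strong, seeded)
\emph{extractor} for entropy $\kappa$ with error $\eps$ if
$\E_{\sigma}\SD(\Ext(X,\sigma),U)\le\eps$ for every $(n,\kappa)$-source $X$,
where the seed $\sigma$ is uniform.

\begin{theorem}[\cite{GUV09}]\label{thm:guv}
There is a universal integer $c\ge1$ such that for all positive integers
$n,m,e,\ell$ with $c(m+e)\le n$ and $\ell\ge c(\log n+e)$, there is an extractor
$\Ext\colon\bits^n\times\bits^\ell\to\bits^m$ for entropy $c(m+e)$ with error
$2^{-e}$, computable in time $\poly(n,\ell)$.
\end{theorem}

In the next two standard facts, $\Ext$ is an extractor for entropy $\kappa$ with
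error $\eps$.

\begin{fact}[Sampling]\label{fact:sample}
If $B\subseteq\bits^m$ has density at most $\beta$, then fewer than $2^\kappa$
inputs $x$ satisfy $\Pr_\sigma[\Ext(x,\sigma)\in B]>\beta+\eps$.
\end{fact}
\begin{proof}
Otherwise $\Ext$ would fail on the uniform distribution over these inputs.
\end{proof}

\begin{fact}[Leakage]\label{fact:leak}
If $X$ has min-entropy at least $\kappa+b+\log(1/\eps)$, and $Z$ is a $b$-bit
string arbitrarily correlated with $X$, then
$\E_\sigma\delta(\Ext(X,\sigma)\mid Z)\le2\eps$.
\end{fact}
\begin{proof}
The values of $Z$ with probability below $\eps2^{-b}$ have total probability at
most $\eps$. Given any other value, $X$ has min-entropy at least $\kappa$.
\end{proof}

\section{The Correlation Breaker}\label{sec:cb}

The function in the next lemma takes a sample from a source, a seed, and an
\emph{advice} string. A product of a few of its values with distinct advice is
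nearly unbiased as soon as one of the seeds is good.

\begin{lemma}\label{lem:cb}
For all integers $n\ge2$, $h\ge\log n$ and $t\ge1$ there is an integer
$d=\Theta(h^2t^3)$ such that, if $d\le n$, there is a $\poly(n)$-time computable
function
\[
\CB\colon\bits^n\times\bits^d\times\bits^h\to\{\pm1\}
\]
with the following property. Let $(X_a)_{a\in A}$, where $A\subseteq\bits^h$, be
arbitrarily correlated $(n,d)$-sources. Call $s_1\in\bits^d$ \emph{good} if
\begin{equation}\label{eq:good}
\Big|\E\prod_{j=1}^{g}\CB(X_{a_j},s_j,a_j)\Big|\le2^{-ht}
\end{equation}
for all $1\le g\le t$, all distinct $a_1,\dots,a_g\in A$, and all
$s_2,\dots,s_g\in\bits^d$. Then at least $3/4$ of the seeds are good.
\end{lemma}

\begin{proof}
Set
\[
\eps=2^{-9ht},\qquad \ell=10cht,\qquad L=c(10ht+t\ell),\qquad d=(2c+5)htL.
\]
Theorem~\ref{thm:guv} gives extractors
$\Ext_0,\Ext_1\colon\bits^n\times\bits^L\to\bits^L$ for entropy $2cL$, where
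\begin{itemize}
\item $\Ext_0$ has error $\eps$ and reads only the first $\ell$ bits of its seed;
\item $\Ext_1$ has error $\eps2^{-t\ell}$.
\end{itemize}
To compute $\CB(x,s,a)$, let $b\in\bits^H$, with $H=2h+1$, consist of $a$, then
its bitwise complement, then a zero. Pad $s$ with zeros to length $n$, let $R^0$
be its first $L$ bits, and for $\tau=1,\dots,H$ let
\[
R^\tau=\begin{cases}
\Ext_{b[\tau]}(x,R^{\tau-1})&\text{if $\tau$ is odd},\\
\Ext_{b[\tau]}(s,R^{\tau-1})&\text{if $\tau$ is even}.
\end{cases}
\]
The output is the first bit of $R^H$, written as a sign.

For the analysis, fix distinct $a_1,\dots,a_g\in A$, with associated strings
$b_1,\dots,b_g$. Let $S_1$ be a uniform seed, and let $S_2,\dots,S_g$ be the
functions of $S_1$ that maximize the left side of~\eqref{eq:good}. The tuples
$\mathbf X=(X_{a_j})_j$ and $\mathbf S=(S_j)_j$ are independent. Let $R_j^\tau$
be the string computed in round $\tau$ of $\CB(X_{a_j},S_j,a_j)$, and let
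$T^\tau$ list the strings of all $g$ computations from the rounds before $\tau$.

Given $T^\tau$, the strings of round $\tau$ are functions of $\mathbf X$ alone
if $\tau$ is odd, and of $\mathbf S$ alone if $\tau$ is even. By induction,
$\mathbf X$ and $\mathbf S$ are therefore independent given $T^\tau$, for every
$\tau$.

Let $J_\tau$ be the set of $j$ such that $b_1[\tau']=1$ and $b_j[\tau']=0$ for
some $\tau'\le\tau$. Then $J_0=\emptyset$, and $J_H=\{2,\dots,g\}$ because the
$a_j$ are distinct. We claim that
\begin{equation}\label{eq:invariant}
\delta\big(R_1^\tau\mid T^\tau,(R_j^\tau)_{j\in J_\tau}\big)\le2\tau\eps
\qquad(0\le\tau\le H).
\end{equation}
This holds for $\tau=0$ since $R_1^0$ is uniform. We give the induction step for
odd $\tau$. For even $\tau$, exchange the roles of $\mathbf X$ and $\mathbf S$,
noting that $S_1$ also has min-entropy $d$.

Let $Q=(T^{\tau-1},(R_j^{\tau-1})_{j\in J_{\tau-1}})$. Each
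$j\in J_\tau\setminus J_{\tau-1}$ uses $\Ext_0$ in round $\tau$, and so reads
only $\ell$ bits of $R_j^{\tau-1}$. Let $P$ be the list of these short seeds.
For each fixed list $\pi$, let $O_\pi$ be the value that
$(R_j^\tau)_{j\in J_\tau}$ would take with $\pi$ in place of $P$. It is a
function of $(\mathbf X,Q)$. Define
\[
\phi_\pi(q,\sigma)=\delta\big(\Ext_{b_1[\tau]}(X_{a_1},\sigma)\mid O_\pi\big),
\quad\text{computed conditioned on }Q=q.
\]
Given $T^{\tau-1}$, the strings of round $\tau-1$ are independent of
$\mathbf X$. So $\mathbf X$ has the same distribution given $T^\tau$ as given
$Q$, and the left side of~\eqref{eq:invariant} equals
\[
\E\phi_P(Q,R_1^{\tau-1})
\le\E\max_\pi\phi_\pi(Q,R_1^{\tau-1})
\le2(\tau-1)\eps+\sum_\pi\E\phi_\pi(Q,U).
\]
The last step applies the induction hypothesis to the $[0,1]$-valued function
$\max_\pi\phi_\pi$. Now
\[
\E\phi_\pi(Q,U)
=\E_\sigma\delta\big(\Ext_{b_1[\tau]}(X_{a_1},\sigma)\mid Q,O_\pi\big).
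\]
The pair $(Q,O_\pi)$ has at most $(\tau+1)tL\le4htL$ bits, both error parameters
are at least $2^{-L}$, and $d\ge2cL+4htL+L$. By Fact~\ref{fact:leak}, each term
of the sum is thus at most twice the error of $\Ext_{b_1[\tau]}$. If
$b_1[\tau]=0$, then $J_\tau=J_{\tau-1}$ and there is a single term, which is at
most $2\eps$. If $b_1[\tau]=1$, there are at most $2^{t\ell}$ terms, each at
most $2\eps2^{-t\ell}$. This proves~\eqref{eq:invariant}.

Let $\Pi$ be the product of the $g$ outputs. Since $H$ is odd, $\Pi$ is
independent of $\mathbf S$ given $T^H$. By~\eqref{eq:invariant} with $\tau=H$,
\[
\E\big|\E[\Pi\mid\mathbf S]\big|
\le\E\big|\E[\Pi\mid\mathbf S,T^H]\big|
=\E\big|\E[\Pi\mid T^H]\big|\le4H\eps\le12h\eps.
\]
By Markov's inequality, at most a $12h\eps2^{ht}$ fraction of the seeds $s_1$
violate~\eqref{eq:good} for this advice tuple. There are at most $2\cdot2^{ht}$
advice tuples, and $24h\eps2^{2ht}\le1/4$.
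\end{proof}

\section{The Two-Source Sub-Extractor}\label{sec:construction}

Set $r=\lceil k^{1/4}\rceil+1$, $m=\lfloor k/(10c^2)\rfloor$, and
\[
M=2^{c(\lceil\log n\rceil+2)},\qquad N=M^{4c},\qquad
D=2^{c(\lceil\log\log N\rceil+2)}.
\]
Let $\CB$ and $d$ be given by Lemma~\ref{lem:cb} with
$h=\lceil\log(nMND)\rceil$ and $t=402rD$. We regard the elements of
$[n]\times[M]\times[N]\times[D]$ as distinct advice strings. We have
$M,N=\poly(n)$ and $d=k^{3/4}\polylog(n)$, with exponents that do not depend on
$C$. So for a large enough constant $C$,
\begin{equation}\label{eq:params}
d=o(k^{4/5})\qquad\text{and}\qquad 2^r\ge12nM.
\end{equation}
Theorem~\ref{thm:guv} provides the following four extractors.
\[
\begin{array}{lcc}
&\text{entropy}&\text{error}\\
\Samp\colon\bits^n\times[M]\to\bits^d&k/4&1/4\\
\Com\colon[N]\times[D]\to[M]&(\log N)/2&1/4\\
\Seed\colon\bits^n\times[M]\to\bits^{3cm}&k/2&1/4\\
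\Out\colon\bits^n\times\bits^{3cm}\to\bits^m&k/2&2^{-2m}
\end{array}
\]
On input $x,y\in\bits^n$ we perform three steps, each in time $\poly(n)$.

\subsubsection*{Step 1 -- Compute the scores}

For $w\in[N]$, \emph{committee} $w$ consists of the $D$ seeds
$s_{w,j}(y)=\Samp(y,\Com(w,j))$, $j\in[D]$. An \emph{alarm} is a pair
$v=(p,i)\in[n]\times[M]$. Its signs and its score are
\[
Z_{v,w}=\prod_{j\in[D]}\CB\big(x_{\le p},\,s_{w,j}(y),\,(p,i,w,j)\big),
\qquad
\Score_v=\sum_{w\in[N]}Z_{v,w}.
\]

\subsubsection*{Step 2 -- Select an index}

Alarm $v$ \emph{rings} if $|\Score_v|\ge3\sqrt{rN}$. Order the alarms
lexicographically, comparing $p$ first. If $(p,i)$ is the last alarm that rings,
set $\Sel(x,y)=i$. If none rings, set $\Sel(x,y)=1$.

\subsubsection*{Step 3 -- Extract}

Output
\[
\SubExt(x,y)=\Out\big(x,\Seed(y,\Sel(x,y))\big).
\]

\section{Analysis of the Construction}\label{sec:analysis}

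Sections~\ref{sec:step1} and~\ref{sec:step2} prove that $\Sel$ can be steered to
any index. Section~\ref{sec:step3} deduces Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:steer}
There is $\Delta=O(d)$ such that for every $i\in[M]$ and all independent
$(n,k/2)$-sources $X,Y$, there are deficiency $\Delta$ subsources $X'\subset X$,
$Y'\subset Y$ with $\Pr[\Sel(X',Y')\ne i]\le2^{-r}$.
\end{proposition}

\subsection{Analysis of Step 1}\label{sec:step1}

Fix $i,X,Y$ as in the proposition. We first choose the alarm that is to ring.

\begin{claim}\label{claim:prefix}
There are $p\in[n]$ and a deficiency $\log n$ subsource $X^*\subset X$ such that
$X^*_{\le p}$ has min-entropy at least $d$ and takes at most $2n2^d$ values.
\end{claim}
\begin{proof}
Let $p(x)$ be the least $p$ with $\Pr[X_{\le p}=x_{\le p}]\le2^{-d}/n$. It lies
in $[n]$ because $k/2\ge d+\log n$. Choose $p$ with $\Pr[p(X)=p]\ge1/n$, and let
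$X^*$ be $X$ conditioned on this event. Each value of $X^*_{\le p}$ then has
probability at most $2^{-d}$. Each also extends, by one bit, a prefix whose
probability under $X$ exceeds $2^{-d}/n$, and there are at most $n2^d$ such
prefixes of length $p-1$.
\end{proof}

Let $u=(p,i)$. Every alarm $v\ge u$ reads a prefix of $X^*$ of min-entropy at
least $d$. We may therefore apply Lemma~\ref{lem:cb} to the advice strings
$a=(p',i',w,j)$ with $(p',i')\ge u$, taking $X_a=X^*_{\le p'}$. This defines the
good seeds. Let $\Gamma(y)\subseteq[N]$ be the set of committees that contain a
good seed.

\begin{claim}\label{claim:committees}
There is a deficiency $1$ subsource $Y^*\subset Y$ such that
$|\Gamma(y)|\ge N-\sqrt N$ for all $y$ in its support.
\end{claim}
\begin{proof}
At most $1/4$ of the seeds are bad. By Fact~\ref{fact:sample} for $\Samp$, for
all but $2^{k/4}$ strings $y$ the set
$B_y=\{\sigma\in[M]:\Samp(y,\sigma)\text{ is bad}\}$ has density at most $1/2$.
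The exceptions have probability at most $2^{-k/4}\le1/2$, and $Y^*$ is obtained
by discarding them. For each remaining $y$, Fact~\ref{fact:sample} for $\Com$
shows that fewer than $\sqrt N$ values of $w$ have $\Com(w,j)\in B_y$ for all
$j$.
\end{proof}

For $v\ge u$ define
\[
G_v(x,y)=\sum_{w\in\Gamma(y)}Z_{v,w}(x,y).
\]
For $y$ in the support of $Y^*$ we have $|G_v-\Score_v|\le\sqrt N$. Fix such a
$y$, and let $\mu_a$ be the $2a$th moment of a sum of $|\Gamma(y)|$ independent
uniform signs.

\begin{claim}\label{claim:moments}
For $1\le a\le200r$ we have $(aN/6)^a\le\mu_a\le(aN)^a$. Moreover, with
expectations over $x\sim X^*$,
\[
\E G_u^{400r}\ge\mu_{200r}-1,
\qquad\text{and}\qquad
\E G_u^{400r}G_v^{2r}\le\mu_{200r}\,\mu_r+1\quad\text{for all }v>u.
\]
\end{claim}
\begin{proof}
The number $\mu_a$ counts the $2a$-tuples over $\Gamma(y)$ in which every
element occurs an even number of times. Each such tuple arises by pairing up the
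positions, in one of $(2a-1)!!$ ways, and assigning an element to each pair. A
tuple whose pairs receive distinct elements arises only once. As
$|\Gamma(y)|-a\ge N/2$, we get
\[
(2a-1)!!\,(N/2)^a\le\mu_a\le(2a-1)!!\,N^a.
\]
The first assertion follows from $(a/3)^a\le a!\le(2a-1)!!\le a^a$.

For the second, expand each expectation into at most $N^{402r}$ monomials in the
signs, and cancel squares. The monomials that become $1$ number exactly
$\mu_{200r}$ and $\mu_{200r}\mu_r$, respectively. Any other monomial is a
nonempty product of at most $402r$ distinct signs whose committees lie in
$\Gamma(y)$. It is therefore a product of at most $t$ values of $\CB$ with
distinct advice, at least one of which has a good seed. By~\eqref{eq:good}, its
expectation is at most $2^{-ht}\le N^{-402r}$ in absolute value.
\end{proof}

\subsection{Analysis of Step 2}\label{sec:step2}

Give the input $(x,y)$ the weight $W=G_u^{400r}$, and let $F$ be the indicator
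of $\Sel(x,y)\ne i$. We show that failure carries little weight.

\begin{claim}\label{claim:weight}
Over $(x,y)\sim(X^*,Y^*)$ we have $\E W\ge1$ and $\E WF\le2^{-r-1}\E W$.
\end{claim}
\begin{proof}
It suffices to prove both bounds for each fixed $y$. Write $\mu=\mu_{200r}$. By
Claim~\ref{claim:moments}, $\mu\ge(32rN)^{200r}$ and $\E W\ge\mu/2\ge1$.

If $F=1$, then either $u$ does not ring or some $v>u$ rings. In the first case
$|G_u|\le4\sqrt{rN}$, and in the second $|G_v|\ge2\sqrt{rN}$. So for every $x$,
\[
WF\le(16rN)^{200r}+\sum_{v>u}\frac{W\,G_v^{2r}}{(4rN)^r}.
\]
Taking expectations, and using Claim~\ref{claim:moments} and~\eqref{eq:params},
\[
\E WF\le2^{-200r}\mu+nM\cdot\frac{2\mu\,(rN)^r}{(4rN)^r}
\le3nM4^{-r}\mu\le2^{-r-2}\mu\le2^{-r-1}\E W.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:steer}]
The value $G_u(x,y)$ is an integer in $[-N,N]$ that depends only on $x_{\le p}$
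and $y$. So the rectangles
\[
\{x:x_{\le p}=\alpha\}\times\{y:G_u(\alpha,y)=\gamma\}
\]
partition the support of $(X^*,Y^*)$ into at most $K=2n2^d(2N+1)$ parts. On each
part $\mathcal R$, the weight is a constant $W_{\mathcal R}\le N^{400r}$.

Call $\mathcal R$ \emph{large} if $\Pr[\mathcal R]\ge1/(2KN^{400r})$. The other
parts contribute at most $1/2\le\frac12\E W$ to $\E W$. Hence, by
Claim~\ref{claim:weight},
\[
\sum_{\mathcal R\text{ large}}\Pr[\mathcal R]\,W_{\mathcal R}\,
\Pr[F=1\mid\mathcal R]
\le2^{-r-1}\E W
\le2^{-r}\sum_{\mathcal R\text{ large}}\Pr[\mathcal R]\,W_{\mathcal R}.
\]
The last sum is positive, so some large $\mathcal R$ has
$\Pr[F=1\mid\mathcal R]\le2^{-r}$. Let $X',Y'$ be $X^*,Y^*$ conditioned on the
two sides of $\mathcal R$. Their deficiencies in $X,Y$ are at most
\[
\Delta=\log n+\log(2KN^{400r})=d+O(rh)=O(d).\qedhere
\]
\end{proof}

\subsection{Analysis of Step 3}\label{sec:step3}

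\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X,Y$ be independent $(n,k)$-sources. Choose $i\in[M]$ for which
$\Seed(Y,i)$ is $1/4$-close to uniform. Let $B$ be the set of values that
$\Seed(Y,i)$ takes with probability above $2\cdot2^{-3cm}$, and let
$\beta=\Pr[\Seed(Y,i)\in B]$. The density of $B$ is at most $\beta/2$, so
$\beta-\beta/2\le1/4$, that is, $\beta\le1/2$. Conditioning on
$\Seed(Y,i)\notin B$ thus gives a deficiency $1$ subsource $Y_1\subset Y$ with
\begin{equation}\label{eq:flat}
\Pr[\Seed(Y_1,i)=\sigma]\le4\cdot2^{-3cm}\qquad\text{for all }\sigma.
\end{equation}

\emph{The sub-extractor property.} Apply Proposition~\ref{prop:steer} to
$i,X,Y_1$. The resulting $X',Y'$ are independent and have min-entropy at least
$k-\Delta-1\ge k-k^{4/5}\ge k/2$. By~\eqref{eq:flat}, $\Seed(Y',i)$ takes each
value with at most $2^{\Delta+2}$ times its uniform probability. Therefore
\[
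\SD\big(\Out(X',\Seed(Y',i)),U\big)
\le2^{\Delta+2}\E_\sigma\SD(\Out(X',\sigma),U)
\le2^{\Delta+2-2m}\le2^{-r}.
\]
Except with probability $2^{-r}$, the string $\Out(X',\Seed(Y',i))$ equals
$\SubExt(X',Y')$. The total error is at most $2^{1-r}\le2^{-k^{1/4}}$.

\emph{The disperser property.} Fix $z\in\bits^m$. By the same calculation,
$\Out(X,\Seed(Y_1,i))$ is $2^{2-2m}$-close to uniform, so it equals $z$ with
probability at least $2^{-m-1}$. Hence for some $\sigma$, the events
$\Out(X,\sigma)=z$ and $\Seed(Y_1,i)=\sigma$ each have probability at least
$2^{-m-1-3cm}$. Conditioning $X$ and $Y_1$ on them gives independent sources of
min-entropy at least $k-2-(3c+1)m\ge k/2$. By Proposition~\ref{prop:steer},
their supports contain $x,y$ with $\Sel(x,y)=i$, and then $\SubExt(x,y)=z$.
\end{proof}

\section{Conclusion and Open Problems}\label{sec:open}

\paragraph{The cost of steering.}
Steering $\Sel$ with error $2^{-r}$ costs $r^3\polylog(n)$ bits of entropy. Can
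an explicit function be steered at cost $O(r+\log n)$? This would be a natural
route to sub-extractors for entropy $O(\log n)$ with error $2^{-\Omega(k)}$.

\paragraph{Low-error extractors.}
Our analysis passes to the rare inputs on which a chosen alarm rings, and says
nothing about the output on typical inputs. As far as we know, constructing
two-source extractors for polylogarithmic entropy with error $n^{-\omega(1)}$
remains open.

\end{document}
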